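# Terminating Laplace sequences and the density of projectively unique polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polytope is *projectively unique* if its face lattice determines it up to a projective transformation. We show that in every dimension $n\ge4$ these polytopes are dense among convex bodies. More specifically, every $n$-polytope with algebraic coordinates becomes projectively unique after adding vertices arbitrarily close to it, and every $(n-1)$-polytope with algebraic coordinates is a facet of a projectively unique $n$-polytope. As a consequence, Shephard's conjecture on subpolytopes of stacked polytopes fails in dimension four, the case that had remained open. The proof places lifts of nets with terminating Laplace sequences in the boundary of a polytope.

## 1 Introduction

Consider a convex polytope $P\subset\mathbb R^n$. A *realization* of $P$ is a polytope with the same face lattice, and $P$ is *projectively unique* if all its realizations are projective images of $P$ [PS74, McM76]. In low dimensions this property is rare. It holds only for polygons with at most four vertices and for 3-polytopes with at most nine edges [Grü03, §4.8].

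We ask which shapes a face lattice can enforce in higher dimensions, and we obtain the following answer.

> *In every dimension $n\ge 4$, every convex body is a limit of projectively unique polytopes.*

The approximating polytope can be required to retain all vertices of a given polytope with algebraic coordinates. We also determine the facets of projectively unique $n$-polytopes for $n\geq 4$: up to projective equivalence, they are exactly the $(n-1)$-polytopes with algebraic coordinates.

Our main application concerns a conjecture of Shephard from 1974 [She74], see also [Kal04, p. 468]. It states that every $n$-polytope can be realized as the convex hull of some of the vertices of a stacked $n$-polytope. Kömhoff proved it for $n=3$ [Köm80]. Adiprasito and Padrol disproved it for $n=5$ and left $n=4$ open [AP16]. We show that it is false for $n=4$.

Three earlier results are closest to ours. Adiprasito and Ziegler used Q-nets to construct infinite families of projectively unique polytopes in each dimension $n\ge69$ [AZ15]. Adiprasito and Padrol showed that every algebraic $d$-polytope is projectively equivalent to a face of a projectively unique polytope, but their construction has no dimension bound in terms of $d$ [AP16]. Below [Bel02] and Dobbins [Dob17] constructed a $(d+2)$-polytope in which one face has a prescribed algebraic projective type in all realizations, without asserting uniqueness of the whole polytope. For $d\ge3$ we strengthen the last two results simultaneously, in the optimal dimension $d+1$.

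The proof has a parallel in the work of Affolter and Fairley on Laplace sequences [AF25]. They study a degenerate Q-net through its lift to a space of higher dimension. In the lift, termination of the Laplace sequence is expressed by parameter spaces passing through a common subspace, and the Kœnigs condition is expressed by points lying in hyperplanes. A face lattice can record both kinds of statement. We replace a vertex of a polytope by a small piece of a lifted net whose Laplace sequence terminates in both directions, so that the two common subspaces are spanned by faces. The sequence then terminates in every realization, and further faces remove the remaining freedom.

We borrow some classical devices. Projection from an edge underlies Richter-Gebert's transmitters [RG96]. Empty ellipsoids give faces, as in the paraboloid construction of Delaunay subdivisions. Algebraic numbers are encoded by sums and products in the manner of von Staudt, as in [AP16].

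### Plan of the paper

Section 2 fixes conventions and Section 3 states the results. Section 4 introduces lifts of point patterns. In Sections 5 and 6 we construct patterns whose lifts are determined by their faces. In Section 7 we insert such a pattern at a vertex of a polytope, and in Section 8 we deduce the main theorems. Section 9 collects some questions.

## 2 Polytopes in $\mathbb R\mathrm P^n$

For background we refer to [Grü03, Zie95]. We represent $x\in\mathbb R^n$ by the vector $(1,x)$, and an $n$-polytope by the pointed cone in $\mathbb R^{n+1}$ spanned by its vertices. Thus vertices are vectors up to positive factors. We identify a face $F$ with its vertex set and write $\langle F\rangle$ for its linear span. A linear form *exposes* $F$ if it vanishes on $F$ and is positive on all other vertices.

The image of the cone in $\mathbb R^{n+1}/\langle F\rangle$ is a pointed cone, the *face figure*, whose faces correspond to the faces containing $F$. Three distinct extreme rays of a pointed cone are linearly independent.

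Let $F$ be a proper face with $\dim F\ge1$. The points beyond the facets containing $F$ and beneath all other facets form an open set that comes arbitrarily close to $F$. Adding such a point produces the *stellar subdivision* of the boundary at $F$ [ES74]. A *frame* consists of $n+2$ points, any $n+1$ of which are linearly independent. A projective transformation is determined by its values on a frame.

A realization $P'$ of $P$ comes with a bijection $v\mapsto v'$ of the vertices. Projective uniqueness means that there is always a linear isomorphism $\Lambda$ with $v'\in\mathbb R_{>0}\Lambda v$ for all $v$. The signs may be ignored.

**Lemma 2.1.** *Let $P'$ be a realization of $P$. If there is a linear isomorphism $\Lambda$ with $v'\in\mathbb R\Lambda v$ for all vertices, then there is one with $v'\in\mathbb R_{>0}\Lambda v$.*

*Proof.* We may assume $v'=\epsilon_vv$ with $\epsilon_v=\pm1$. Let $V_\pm$ be the span of the vertices with $\epsilon_v=\pm1$. If $h$ exposes a facet of $P$, then $h$ or $-h$ exposes the corresponding facet of $P'$. Hence all vertices outside this facet have the same sign, and the span of the facet contains $V_+$ or $V_-$. The spans of all facets intersect in $0$, so $\mathbb R^{n+1}=V_+\oplus V_-$. Take the map that equals $\pm\mathrm{id}$ on $V_\pm$. ∎

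## 3 Definitions and results

Throughout, $n\ge4$. Convex bodies are compared in the Hausdorff metric.

**Definition 3.1.** A point is *algebraic* if its coordinates are real algebraic numbers, and a polytope is *algebraic* if its vertices are. A *subpolytope* of $Q$ is the convex hull of some vertices of $Q$. A polytope is *stacked* if it arises from a simplex by repeated stellar subdivisions at facets.

**Theorem 3.2.** *For every algebraic $n$-polytope $P\subset\mathbb R^n$ and every $\varepsilon>0$, there is a projectively unique $n$-polytope within distance $\varepsilon$ of $P$ that has $P$ as a subpolytope. In particular, projectively unique polytopes are dense among the convex bodies in $\mathbb R^n$.*

**Theorem 3.3.** *An $(n-1)$-polytope is projectively equivalent to a facet of a projectively unique $n$-polytope if and only if it is projectively equivalent to an algebraic polytope.*

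**Remark 3.4.** Both theorems fail for $n\le3$, by the classification recalled in the introduction. Applying Theorem 3.3 to a pyramid shows that every algebraic polygon is a 2-face of a projectively unique 4-polytope.

Density settles the remaining case of Shephard's conjecture.

**Theorem 3.5.** *For every $n\ge4$, in particular for $n=4$, there is an $n$-polytope no realization of which is a subpolytope of a stacked $n$-polytope.*

Here is a second application. Chen and Padrol [CP17] study realizations whose $i$-faces avoid a ball and whose $j$-faces cut it. The weakest of their strong conditions, $(i,j)=(0,n-1)$, forces the sphere to meet every facet. Even this can be impossible.

**Corollary 3.6.** *There is an $n$-polytope such that in no realization does a quadric meet all facets.*

All these results follow from one local statement, for which we need two definitions.

**Definition 3.7.** A vertex $x$ of an $n$-polytope is *split* if there are faces $G_1,G_2$ of dimensions $n-3$ and $1$ such that $G_1\cup\{x\}$ and $G_2\cup\{x\}$ are faces and
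$$\mathbb R^{n+1}=\mathbb Rx\oplus\langle G_1\rangle\oplus\langle G_2\rangle .$$

**Definition 3.8.** A set $Z$ of vertices of an $n$-polytope is *locked* if there is a family $\mathcal F$ of faces contained in $Z$ with the following property. Whenever an injection $z\mapsto z'$ of $Z$ into the vertex set of an $n$-polytope maps each member of $\mathcal F$ to a face of the same dimension, there is a linear isomorphism $\Lambda$ with $z'\in\mathbb R\Lambda z$ for all $z\in Z$.

A locked set stays locked under changes of the polytope that preserve the vertices in $Z$ and the faces in $\mathcal F$.

**Theorem 3.9.** *Let $x$ be a split vertex of an algebraic $n$-polytope $P$. Let $V$ be the set of the other vertices and $W\subset V$ the set of neighbors of $x$. Every neighborhood of $x$ contains a finite set $C$ of algebraic points such that*

1. *$V\cup C$ is the vertex set of an $n$-polytope $\tilde P$,*
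2. *every face of $P$ not containing $x$ is a face of $\tilde P$,*
3. *$C\cup W$ is locked in $\tilde P$.*

## 4 Lifts of patterns

Put $m=n-3$, and write points of $\mathbb R^{m+1}$ as $y=(s,t)$ with $s\in\mathbb R^m$ and $t\in\mathbb R$. Set $c(s)=(s,|s|^2)$ and $c(t)=(t,t^2)$. The *lift* of $y$ is
$$\hat y=(1,c(s),c(t))\in\mathbb R\oplus\mathbb R^{m+1}\oplus\mathbb R^2=\mathbb R^{n+1}.$$
We denote the second and third summands by $A_1$ and $A_2$. Through $h(y):=h(\hat y)$, the linear forms on $\mathbb R^{n+1}$ are identified with the polynomials
$$h(s,t)=\alpha|s|^2+\beta t^2+u\cdot s+vt+\gamma. \tag{4.1}$$

**Remark 4.1.** For $n=4$, the lift of $\mathbb Z^2$ is a Q-net in $\mathbb R\mathrm P^4$, that is, its elementary quadrilaterals are planar. Its two Laplace transforms are the intersection points of opposite sides,
$$[0,0,0,1,2t+1]\quad\text{and}\quad[0,1,2s+1,0,0].$$
Both are Laplace degenerate in the sense of [AF25], and the two families of parameter planes pass through the lines $A_1$ and $A_2$. Nets with two degenerate Laplace transforms of this kind are Kœnigs nets [KMT23], and they are sums of two curves in homogeneous coordinates [BPR20]. Lemma 4.4 derives this form from the face lattice.

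**Definition 4.2.** A *pattern* is a finite non-empty set $X\subset\mathbb R^{m+1}$ with finitely many *holes*. A hole is a solid ellipsoid
$$\alpha|s-s_0|^2+\beta(t-t_0)^2\le\rho,\qquad\alpha,\beta,\rho>0, \tag{4.2}$$
with points of $X$ on its boundary and none in its interior. The *rows* and *columns* of $X$ are its non-empty intersections with the sets $\mathbb R^m\times\{t\}$ and $\{s\}\times\mathbb R$, respectively.

**Definition 4.3.** A *model* of $X$ is an $n$-polytope with distinct vertices $v_y$ for $y\in X$, and with faces $G_1,G_2$ of dimensions $m$ and $1$ containing no $v_y$, such that:

1. for each row, its vertices together with $G_1$ form a face of dimension $m+1$;
2. for each column, its vertices together with $G_2$ form a face of dimension $2$;
3. for each hole $E$, the $v_y$ with $y\in X\cap E$ form a face, and they have the same rank as the corresponding lifts $\hat y$.

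The polytope may have further vertices. The pattern is *rigid* if for every model there is a linear isomorphism $\Lambda$ with $v_y\in\mathbb R\Lambda\hat y$ for all $y\in X$.

**Lemma 4.4.** *Suppose that every row of $X$ meets a column with at least three points. In every model there are linear coordinates such that $\langle G_i\rangle=A_i$ and, after positive rescaling,*
$$v_{(s,t)}=\pm(1,p(s),q(t)).$$
*The sign is constant along rows and along columns. The maps $p$ and $q$ are injective, and neither takes three collinear values.*

*Proof.* In the 3-dimensional quotient by $\langle G_1\rangle$, the vertices of a row map to a single extreme ray of the face figure, and different rows give different rays. The same holds for columns in the quotient by $\langle G_2\rangle$.

Consider a column with at least three points. The span of its face is 3-dimensional and maps onto the quotient by $\langle G_1\rangle$. It is therefore complementary to $\langle G_1\rangle$. Hence $H=\langle G_1\rangle\oplus\langle G_2\rangle$ is a hyperplane that contains no vertex of this column.

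Choose coordinates with $\langle G_i\rangle=A_i$, so that the first coordinate has kernel $H$. This coordinate has constant sign along rows and columns, and by the hypothesis it is non-zero on every row. Divide each $v_y$ by its first coordinate. The result modulo $A_1$ depends only on $t$, and modulo $A_2$ it depends only on $s$. The last claim follows from the independence of distinct extreme rays, two or three at a time. ∎

**Lemma 4.5.** *In this situation, for every hole $E$ there are affine functions $f$ and $g$, with $g$ non-constant, such that $f(p(s))+g(q(t))$ vanishes on $X$ exactly at the points of $E$. Its non-zero values have constant sign along each row and each column.*

*Proof.* Evaluate a form exposing the face of $E$ on $(1,p(s),q(t))$. The form is positive on $G_2$, so $g$ is non-constant. ∎

## 5 Tiles

We now choose holes that force $p$ and $q$ to take their values on a paraboloid and a parabola. Let $\Theta\subset\mathbb R$ be a union of $r$ cosets of $\mathbb Z$, one of which is $\mathbb Z$.

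A *coordinate pair* is one of the ordered pairs $(s_k,t)$ or $(t,s_k)$. A pattern in the $(\xi,\eta)$-plane is *placed* in a coordinate pair by identifying $(\xi,\eta)$ with that pair. Its ellipses extend to ellipsoids (4.2) with the same centers.

**Definition 5.1.** The *tiles* are the following patterns.

1. *Rulers.* The points of $\Theta\cap[0,2]$ on a coordinate axis. The holes are the balls that have two consecutive points as a diameter.
2. *Trapezoids.* All sets
$$\{(a,0),(a',0),(b,1),(b',1)\}\quad\text{and}\quad\{(0,a),(0,a'),(e_1,b),(e_1,b')\}$$
with coordinates in $\Theta\cap[0,6]$, such that $a\ne a'$, $b\ne b'$, and the segments $aa'$ and $bb'$ have the same perpendicular bisector. Here $a,a',b,b'$ lie in $\mathbb R^m$ in the first case and in $\mathbb R$ in the second. The hole is the ball with the four points on its boundary and center of the form $(\frac{a+a'}2,\lambda)$ or $(\lambda e_1,\frac{a+a'}2)$, respectively.
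3. *Double ellipses.* The points
$$(\pm8,0),\ (\pm7,\pm1),\ (\pm2,\pm2),\qquad(\pm8,10),\ (\pm7,10\pm2),\ (\pm2,10\pm4),$$
with holes $\xi^2+15\eta^2\le64$ and $4\xi^2+15(\eta-10)^2\le256$, placed in any coordinate pair.
4. *The cross.* The points $\pm e_1,\dots,\pm e_{m+1}$, with the unit ball as hole.

The *body* of a tile is the union of its holes. The number of tiles and the diameters of their bodies are bounded in terms of $m$ and $r$.

**Definition 5.2.** A *box* $B=B_s\times B_t\subset\mathbb R^m\times\mathbb R$ is a product of intervals with integer endpoints and lengths at least $20$. A *copy* of a tile in a pattern $X$ is an integer translate whose points belong to $X$, and whose holes are holes of $X$ containing no further points of $X$.

We say that $X$ *covers* $B$ if the following holds for every tile. Each integer translate of its $s$-projection that lies in $B_s$ is the projection of a copy with points in $B$, and likewise for the $t$-projection and $B_t$.

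**Lemma 5.3.** *There is a periodic arrangement of integer translates of the tiles, with pairwise disjoint bodies, such that every sufficiently large box is covered by the translates whose points it contains. The required side length depends only on $m$ and $r$.*

*Proof.* Choose an integer $D=D(m,r)$ such that one integer translate of each tile fits into $(0,D)^{m+1}$, with disjoint bodies. Put $M=D^{m+1}+1$ and repeat this cube along the lattice
$$\Gamma=\Big\{y\in\mathbb Z^{m+1}:\ \sum_iy_iD^{i-1}\equiv0 \pmod M\Big\}.$$
If $y\in\Gamma$ and all $|y_i|<D$, then the sum has absolute value less than $M$. It therefore vanishes, which forces $y=0$. So the open cubes are disjoint.

Since $D$ is invertible modulo $M$, any $M$ consecutive integer points on an axis-parallel line include a point of $\Gamma$. Thus side length $M+D$ suffices. ∎

For the rest of this section, $X$ covers a box $B$ and satisfies the hypothesis of Lemma 4.4, and $p,q$ come from a model. The trapezoids ensure that $p$ and $q$ are defined on all of $\Theta^m\cap B_s$ and $\Theta\cap B_t$.

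**Lemma 5.4.** *Let $a\neq a'$ and $b\neq b'$ be points of $\Theta^m\cap B_s$, all within distance $5$ of each other, such that $aa'$ and $bb'$ have the same perpendicular bisector. Then $p(a')-p(a)$ is parallel to $p(b')-p(b)$. The same holds for $q$.*

*Proof.* The bisector of $aa'$ has the equation $2s\cdot(a'-a)=|a'|^2-|a|^2$. So $c(a')-c(a)$ is parallel to $c(b')-c(b)$, and the lifts of the corresponding trapezoid have rank three. Hence for some $t$ there is a linear dependence between
$$(1,p(a),q(t)),\quad(1,p(a'),q(t)),\quad(1,p(b),q(t+1)),\quad(1,p(b'),q(t+1)).$$
As $q(t)\ne q(t+1)$, the first two coefficients sum to zero, and so do the last two. This is the claim. The argument for $q$ is symmetric. ∎

A *coordinate line* is either $B_t$, or the intersection of $B_s$ with an axis-parallel line through integer points. We parametrize it by its varying coordinate $a\in I$ and write $z(a)$ for the corresponding value of $q$ or $p$. The next proof begins with the classical recurrence for affinely regular polygons [Cox69].

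**Lemma 5.5.** *On every coordinate line there is an injective affine map $L$ with $z(j)=L(j,j^2)$ for all integers $j\in I$.*

*Proof.* Put $d_j=z(j+1)-z(j)$. Consecutive differences are independent by Lemma 4.4. By Lemma 5.4, $d_{j-1}+d_j+d_{j+1}$ is parallel to $d_j$, so $d_{j-1}+d_{j+1}=\tau_jd_j$ for some $\tau_j$. By the same lemma,
$$z(j+3)-z(j-1)=\tau_jd_j+\tau_{j+1}d_{j+1}$$
is parallel to $d_j+d_{j+1}$. Hence $\tau_j=\tau$ is constant:
$$d_{j-1}+d_{j+1}=\tau d_j. \tag{5.1}$$
In particular, on every coordinate line the points $z(j)$ span a plane. For $d'_j=z(j+2)-z(j)$, Equation (5.1) gives
$$d'_{j-2}+d'_{j+2}=(\tau^2-2)\,d'_j. \tag{5.2}$$

Take a copy of a double ellipse whose $\eta$-direction projects into the given line. Its $\xi$-direction projects into another coordinate line. By Lemma 4.5, the points of its two holes satisfy equations
$$F(\xi)+G(\eta)=0\quad\text{and}\quad F'(\xi)+G'(\eta)=0.$$
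Here $F,F'$ come from affine functions on the plane of the $\xi$-line, and $G,G'$ from affine functions on the plane of the $\eta$-line.

All four affine functions are non-constant. Indeed, each hole has three points with distinct $\xi$ and distinct $\eta$, and these give non-collinear points in both planes. So if one function in an equation were constant, the other would be too, contrary to Lemma 4.5.

Since $G(1)=G(-1)$, we have $G(1)\ne G(0)$, and (5.1) yields
$$\frac{F(2)-F(8)}{F(7)-F(8)}=\frac{G(2)-G(0)}{G(1)-G(0)}=\tau+2.$$
In the same way, $G'(12)=G'(8)$ and (5.2) yield
$$\frac{F'(2)-F'(8)}{F'(7)-F'(8)}=\frac{G'(14)-G'(10)}{G'(12)-G'(10)}=\tau^2.$$
Now $F(2)=F(-2)$ and $F'(2)=F'(-2)$, so $F$ and $F'$ have proportional linear parts. Thus $\tau^2=\tau+2$. The root $\tau=-1$ would give $z(j+3)=z(j)$. Hence $\tau=2$, and $z(j)$ is a quadratic polynomial in $j$. Since its values span a plane, $L$ is injective. ∎

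A *reparametrization* is a strictly increasing map $\varphi\colon\Theta\to\mathbb R$ that fixes the integers and satisfies $\varphi(a+b)=\varphi(a)+\varphi(b)$ whenever $a,b,a+b\in\Theta$.

**Lemma 5.6.** *On every coordinate line there is a reparametrization $\varphi$ with $z(a)=L(\varphi(a),\varphi(a)^2)$ for all $a\in\Theta\cap I$.*

*Proof.* Let $a,a+1\in\Theta\cap I$ be non-integers. For three consecutive integers $j$, Lemma 5.4 gives
$$z(a+1)-z(j)=\lambda_j\big(z(a)-z(j+1)\big). \tag{5.3}$$
Suppose that $z(a)$ is not in the plane $L(\mathbb R^2)$. Reducing (5.3) modulo the direction of this plane shows that $\lambda_j$ does not depend on $j$. Subtracting consecutive equations then gives $d_j=\lambda_jd_{j+1}$, a contradiction.

So we may write $z(a)=L(\xi,\eta)$ and $z(a+1)=L(\xi',\eta')$. By (5.3),
$$\big((j+1)^2-\eta\big)(j-\xi')=(j^2-\eta')(j+1-\xi).$$
The cubic terms cancel and there are three solutions $j$, so this is an identity of polynomials. Comparing coefficients gives $\xi'=\xi+1$, $\eta=\xi^2$ and $\eta'=\xi'^2$. Thus $z$ has the asserted form for an injective map $\varphi$ that fixes the integers and satisfies $\varphi(a+1)=\varphi(a)+1$. This rule extends $\varphi$ to $\Theta$.

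Next take a ruler that projects into the given line, and let $a,a'$ be consecutive points of it. The ruler lies in one row or column. By Lemma 4.5, there is a quadratic polynomial that vanishes at $\varphi(a)$ and $\varphi(a')$ and has constant non-zero sign at the other values of $\varphi$ on the ruler. So $\varphi(a)$ and $\varphi(a')$ are adjacent in the cyclic order of these values on $\mathbb R\mathrm P^1$. Consequently $\varphi$ preserves or reverses the cyclic order of the ruler. It fixes both endpoints and the midpoint, so it is increasing.

For additivity we may shift by integers and assume $a\in(0,1]$ and $b\in(1,2]$. Let $j$ be the left endpoint of $I$. By Lemma 5.4, the chords with parameters $(j,j+a+b)$ and $(j+a,j+b)$ are parallel. The chord of the standard parabola with parameters $\xi,\xi'$ has slope $\xi+\xi'$. Hence $\varphi(a+b)=\varphi(a)+\varphi(b)$. ∎

**Proposition 5.7.** *There are affine isomorphisms $L_1,L_2$ and reparametrizations $\varphi_1,\dots,\varphi_{m+1}$ such that*
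$$p(s)=L_1c\big(\varphi_1(s_1),\dots,\varphi_m(s_m)\big),\qquad q(t)=L_2c\big(\varphi_{m+1}(t)\big) \tag{5.4}$$
*on $\Theta^m\cap B_s$ and $\Theta\cap B_t$. If two boxes covered by $X$ share an integer cube of side $2$, then they have the same $L_1,L_2,\varphi_1,\dots,\varphi_{m+1}$.*

*Proof.* For $q$, and for $p$ when $m=1$, the formula is Lemma 5.6. Let $m\ge2$. By Lemmas 5.4 and 4.4, $p$ maps rectangles of diameter at most $5$ to parallelograms. The axis-parallel rectangles show that $p$ is a sum of functions of one coordinate each. By Lemma 5.6, there are vectors $p_0,u_k,w_k$ with
$$p(s)=p_0+\sum_k\big(\varphi_k(s_k)\,u_k+\varphi_k(s_k)^2\,w_k\big).$$
A square with integer vertices $s\pm e_k$, $s\pm e_l$ gives $w_k=w_l$. This proves (5.4) with an affine map $L_1$.

Consider the linear map $(1,a,b)\mapsto(1,L_1a,L_2b)$. Its image contains $v_y$ for all $y\in X\cap B\cap\Theta^{m+1}$. The lifts of the cross span a hyperplane, because a polynomial (4.1) vanishing on the cross is a multiple of $|s|^2+t^2-1$. So the image contains a facet of the model and a vertex outside that facet. The map is therefore invertible, and so are $L_1$ and $L_2$.

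Finally, the integer points of a cube of side $2$ determine $L_1$ and $L_2$. The remaining points of $\Theta^{m+1}$ in the cube then determine the $\varphi_i$. ∎

## 6 Rigid patterns

To remove the reparametrizations we add holes that encode multiplication. These are chosen first. The tiles are then inserted at a much smaller scale, which is possible because Lemma 5.3 depends on $\Theta$ only through $r$.

**Proposition 6.1.** *Let $\Omega\subset\mathbb R^{m+1}$ be non-empty, open and connected. Let $X_0$ be a finite set of algebraic points outside $\Omega$, such that $\{s\}\times\mathbb R$ and $\mathbb R^m\times\{t\}$ meet $\Omega$ for every $(s,t)\in X_0$. Then $X_0$ is contained in a rigid pattern of algebraic points whose holes and remaining points lie in $\Omega$.*

*Proof.* *Construction.* Choose a primitive element $\theta\in(0,1)$ of the field generated by the coordinates of $X_0$. Let $\nu$ be its degree and put $\omega=\sqrt{4-3\theta^2}$. For $0\le j<\nu$, let $Y_j$ be the planar pattern with points
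$$(\pm1,\pm\theta^j),\quad(2,0),\quad(\omega,\theta^{j+1})$$
and hole $\xi^2+3\theta^{-2j}\eta^2\le4$.

Place each $Y_j$ in each coordinate pair. After rational scalings and translations, the resulting holes are disjoint and lie in $\Omega$. Let $X_1$ consist of $X_0$ and the new points, and let $\Omega'$ be $\Omega$ minus the holes. Then $\Omega'$ is open and connected. Every line that meets $\Omega$ also meets $\Omega'$, since the holes form a compact subset of $\Omega$.

Hence there are finitely many closed axis-parallel cubes in $\Omega'$, with rational corners, such that the union of their interiors is connected and their projections contain every $s$ and every $t$ occurring in $X_1$.

Write $b_0,\dots,b_{\nu+1}$ for $1,\theta,\dots,\theta^\nu,\omega$, and put
$$\Theta_0=\Big\{\sum_i\frac{a_i}{k}\,b_i:\ a_i\in\mathbb Z,\ |a_i|\le k^2\Big\}.$$
Choose $k$ so that $\Theta_0$ contains all coordinates of $X_1$. Require also that the scaling factors, the coordinates of the translations and the coefficients of the minimal polynomial of $\theta$ have the form $a/k$ with $a\in\mathbb Z$, $|a|\le k^2$.

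Let $N$ be a multiple of $k$ and of the denominators of the corners of the cubes. Scaling acts linearly on lifts and takes holes to holes. So Section 5 applies with $\mathbb Z$ replaced by $\frac1N\mathbb Z$ and with $\Theta=\Theta_0+\frac1N\mathbb Z$. The number of cosets is at most $|\Theta_0|$, independently of $N$.

Add to $X_1$ all tiles of the arrangement in Lemma 5.3 whose points lie in one of the cubes. Their bodies have diameter $O(1/N)$. For large $N$ they lie in $\Omega'$, and we obtain a pattern $X$ that covers every cube. We also take $N$ so large that cubes with overlapping interiors share a lattice cube of side $2/N$, and that no other conjugate of $\theta$ is within $1/N$ of $\theta$.

*Rigidity.* Every row of $X$ meets a ruler in the $t$-direction, so Lemma 4.4 applies to any model. By Proposition 5.7 and the choice of the cubes, (5.4) holds on all of $X$, with the same maps $L_1,L_2,\varphi_i$ throughout. It remains to show that each $\varphi_i$ is the identity.

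Adding the numbers $\pm b_i/k$ one at a time shows that every reparametrization satisfies
$$\varphi\Big(\sum_i\frac{a_i}k\,b_i\Big)=\sum_i\frac{a_i}k\,\varphi(b_i)\qquad\text{for }|a_i|\le k^2. \tag{6.1}$$
Fix a coordinate pair, and let $\psi$ and $\varphi$ be the reparametrizations of its two coordinates. By (6.1), they commute with the scaling and translation used for $Y_j$. Lemma 4.5 and (5.4) therefore give a non-zero polynomial $\alpha\xi^2+\beta\eta^2+u\xi+v\eta+\gamma$ that vanishes at
$$(\pm1,\pm\varphi(\theta^j)),\quad(2,0),\quad(\psi(\omega),\varphi(\theta^{j+1})).$$
The first five points determine the polynomial up to a factor, and the last point gives
$$\psi(\omega)^2+3\,\frac{\varphi(\theta^{j+1})^2}{\varphi(\theta^j)^2}=4\qquad(0\le j<\nu). \tag{6.2}$$

Reparametrizations preserve positivity. So the ratio $\varphi(\theta^{j+1})/\varphi(\theta^j)$ is independent of $j$, and $\varphi(\theta^j)=\varphi(\theta)^j$ for $j\le\nu$. By (6.1), $\varphi(\theta)$ is a root of the minimal polynomial of $\theta$. Since $\varphi$ is increasing and fixes $\frac1N\mathbb Z$, this root is within $1/N$ of $\theta$. Hence $\varphi(\theta)=\theta$, and (6.2) gives $\psi(\omega)=\omega$.

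Every coordinate occurs in both positions of a coordinate pair. Thus every $\varphi_i$ fixes $b_0,\dots,b_{\nu+1}$, and hence all of $\Theta$. ∎

## 7 Locking a vertex

In this section we prove Theorem 3.9, and we keep its notation. Let $G_1,G_2$ split $x$. Choose algebraic linear coordinates with $x=(1,0,0)$ and $\langle G_i\rangle=A_i$.

An algebraic form exposing $G_2\cup\{x\}$ vanishes on $\mathbb Rx\oplus A_2$, so we may take it as the last coordinate of $A_1$. We proceed likewise for $G_1\cup\{x\}$. In the notation (4.1),
$$|s|^2\ \text{ exposes }\ G_2\cup\{x\},\qquad t^2\ \text{ exposes }\ G_1\cup\{x\}. \tag{7.1}$$
Note that $x$ is the lift of the origin. Let $U\subset\mathbb R^{m+1}$ be the open ball of radius $\varepsilon$ about the origin.

**Lemma 7.1.** *If $\varepsilon$ is small, the following holds for every pattern $X$ with points and holes in $U$. The set $V\cup\{\hat y:y\in X\}$ is the vertex set of an $n$-polytope $P_X$, which is a model of $X$ with $v_y=\hat y$. Every face of $P$ not containing $x$ is a face of $P_X$.*

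*Proof.* For each face of $P$ not containing $x$, including the empty face, fix an exposing form. For small $\varepsilon$ these forms are positive on the lift of $U$. So the new cone is pointed and these faces persist. The cone has full dimension because $G_1$, $G_2$ and any $\hat y$ span $\mathbb R^{n+1}$.

By (7.1) and continuity, there is $\mu>0$ with the following property for small $\varepsilon$ and all $(s_0,t_0)\in U$. The form $|s-s_0|^2$ vanishes on $G_2$ and is at least $\mu$ on $V\setminus G_2$. The form $(t-t_0)^2$ vanishes on $G_1$ and is at least $\mu$ on $V\setminus G_1$. For $(s_0,t_0)\in X$ these forms expose the required column and row faces, which have the right dimensions. Their sum exposes the lift of $(s_0,t_0)$.

A hole (4.2) in $U$ satisfies $\rho\le\min(\alpha,\beta)\varepsilon^2$. At a vertex $w\in V$ with first coordinate $w_0$, the form $\alpha|s-s_0|^2+\beta(t-t_0)^2-\rho$ is therefore at least
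$$\min(\alpha,\beta)\,(\mu-\varepsilon^2|w_0|),$$
where we used $G_1\cap G_2=\emptyset$. This is positive for small $\varepsilon$, so the form exposes the required face. ∎

Fix such an $\varepsilon$. To tie the neighbors of $x$ to the pattern, we bound the pattern by facets that pass through them.

**Lemma 7.2.** *There are sets $\Omega,X_0\subset U$ as in Proposition 6.1, and for every $w\in W$ there are $n$ linearly independent forms, such that each of these forms $h$ satisfies:*

1. *$h(w)=0$, and $h>0$ on $V\setminus\{w\}$;*
2. *$h>0$ on $\Omega$, and $h\ge0$ on $X_0$;*
3. *the lifts of the zeros of $h$ in $X_0$ span $\ker h$.*

*Proof.* The forms exposing the edge $xw$ make up a non-empty open cone in the space of forms vanishing at $x$ and $w$. Taking the gradient at the origin maps this space onto $\mathbb R^{m+1}$. Indeed, any $u\cdot s+vt$ can be made to vanish at $w$ by adding a multiple of $|s|^2+t^2$, which is positive at $w$.

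Hence we can choose forms $k_i$ exposing $xw$, indexed by $i=(w,j)\in W\times\{1,\dots,n\}$, whose gradients $g_i$ are pairwise distinct unit vectors with no zero coordinate. Choose forms $\ell_w$ with $\ell_w(x)=1$ and $\ell_w(w)=0$, and put $h_i=k_i+\delta\ell_w$. For small $\delta>0$ these forms satisfy (1). As $\delta\to0$, we have coefficientwise
$$\delta^{-1}h_i(\delta y)\longrightarrow1+g_i\cdot y .$$
On the segment from $0$ to $-g_i$, the $i$-th limit function vanishes only at the endpoint, where it has a simple zero. All other limit functions are positive on this segment. So for small $\delta$ there are points $y_i\in U$ such that:

- all the forms are positive on the segment $[0,y_i)$;
- $h_i$ is the only one of the forms that vanishes at $y_i$;
- no partial derivative of $h_i$ vanishes at $y_i$.

Fix such a $\delta$. Property (1) and the existence of the $y_i$ persist under small perturbations of $h_i$ within the hyperplane of forms vanishing at $w$.

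The restriction of (4.1) to the $(s_1,t)$-plane has discriminant $4\alpha\beta\gamma-\alpha v^2-\beta u_1^2$. This cubic is irreducible, so it does not vanish identically on a hyperplane. After a perturbation, we may therefore assume that each $h_i$ is an irreducible quadratic polynomial with algebraic coefficients, and that the $n$ forms belonging to each $w$ are independent.

Let $\Omega$ be the connected component of the origin in $\{y\in U:h_i(y)>0\text{ for all }i\}$. A small piece of the quadric $h_i=0$ around $y_i$ lies in the boundary of $\Omega$. The other forms are positive on it, and all axis-parallel lines through its points enter $\Omega$.

A polynomial (4.1) vanishing on this smooth piece is a multiple of $h_i$, by irreducibility. So the lifts of the piece span $\ker h_i$. Algebraic points are dense in the piece, and we can choose $n$ of them whose lifts span $\ker h_i$. Let $X_0$ consist of all the chosen points. ∎

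*Proof of Theorem 3.9.* Take $\varepsilon$ so small that the lift of $U$ lies in the given neighborhood of $x$. Apply Proposition 6.1 to the sets in Lemma 7.2, and let $C$ be the lift of the resulting rigid pattern $X$. By Lemma 7.1, $\tilde P=P_X$ has the first two properties.

Each $h_i$ exposes a facet of $\tilde P$ that consists of $w$ and points of $C$, and these points of $C$ already span $\ker h_i$. Let $\mathcal F$ consist of these facets and the faces in Definition 4.3. The vertices of $G_1$ and $G_2$ are neighbors of $x$, because $G_i\cup\{x\}$ is a pyramid. So all members of $\mathcal F$ lie in $C\cup W$.

An injection as in Definition 3.8 produces a model of $X$. By rigidity, there is $\Lambda$ with $z'\in\mathbb R\Lambda z$ for all $z\in C$. The image of the facet exposed by $h_i$ then spans $\Lambda(\ker h_i)$. Hence, for $w\in W$,
$$w'\in\bigcap_{j=1}^n\Lambda\big(\ker h_{(w,j)}\big)=\mathbb R\Lambda w.\qquad∎$$

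## 8 Projectively unique polytopes

We first check that split vertices are plentiful.

**Lemma 8.1.** *The apex of a pyramid is split, and so is every vertex of a simplicial polytope.*

*Proof.* In both cases every proper face containing the vertex $x$ is a pyramid with apex $x$. It therefore suffices to find, in the vertex figure at $x$, a ridge and an edge with complementary spans.

Take any ridge $R$ of the vertex figure, and let $f_1,f_2$ expose the two facets containing it. The vertices outside $R$ induce a connected graph. Indeed, in an affine chart each of them is joined by an increasing edge path to the face on which $f_1+f_2$ is maximal. The ratio $f_1:f_2$ takes both values $0:1$ and $1:0$ on these vertices, so it changes along some edge. The span of that edge is complementary to $\langle R\rangle=\ker f_1\cap\ker f_2$. ∎

*Proof of Theorem 3.3.* Given an algebraic $(n-1)$-polytope, apply Theorem 3.9 to the apex of an algebraic pyramid over it. The base remains a facet and the whole vertex set becomes locked. By Lemma 2.1 the result is projectively unique.

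Conversely, as observed in [AP16], every polytope has an algebraic realization by the Tarski–Seidenberg theorem. So a projectively unique polytope and its facets are projectively equivalent to algebraic polytopes. ∎

For density we lock many vertices, with overlaps large enough to make the resulting projective transformations agree.

*Proof of Theorem 3.2.* All points added below are algebraic and as close as we wish to the current polytope. Stellar subdivisions at all proper faces of positive dimension, in order of decreasing dimension, make $P$ simplicial and retain its vertices. So we may assume that $P$ is simplicial.

Subdivide each facet $F$ of $P$ with a new vertex $x_F$. For each ridge $R=F\cap F'$ of $P$, choose a vertex $a\in R$ and subdivide successively at
$$R,\qquad(R\setminus\{a\})\cup\{r_1\},\qquad(R\setminus\{a\})\cup\{r_2\},$$
with new vertices $r_1,r_2,r_3$. Each of these three faces has link $\{x_F,x_{F'}\}$. So $r_1,r_2,r_3$ are adjacent to both $x_F$ and $x_{F'}$. Since they are chosen from open sets, we can make $R\cup\{r_1,r_2,r_3\}$ a frame.

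These subdivisions destroy no edge, because $n-2\ge2$. In the resulting simplicial polytope the $x_F$ are pairwise non-adjacent, and their sets of neighbors $W_F$ cover all other vertices. Moreover, $W_F\cap W_{F'}$ contains a frame whenever $F$ and $F'$ share a ridge.

Apply Theorem 3.9 to the vertices $x_F$ one after another, replacing $x_F$ by a set $C_F$. No proper face contains two of the $x_F$. Hence each step preserves all facets at the remaining $x_{F'}$, which stay split and have the same neighbors. It also preserves the faces that lock the earlier sets. We obtain a polytope $Q$ with subpolytope $P$, whose vertex set is the union of the locked sets $C_F\cup W_F$.

In any realization of $Q$, each of these sets is moved by a projective transformation. For adjacent facets $F,F'$ the two transformations agree on a frame, so they are equal. The facet graph of $P$ is connected, so all the transformations coincide. By Lemma 2.1, $Q$ is projectively unique. The last claim follows because algebraic polytopes are dense among convex bodies. ∎

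The next proof uses Shephard's observation that subpolytopes of stacked polytopes cannot approximate a ball [She74], see also [AP16]. We give the argument in its projective form.

*Proof of Theorem 3.5.* Let $Q_k$ be projectively unique polytopes converging to the unit ball $\mathbb B$. Suppose that each $Q_k$ has a realization that is a subpolytope of a stacked $n$-polytope. After a linear isomorphism, the vertices of $Q_k$ itself are extreme rays of the cone over that stacked polytope. Let $S_k\supset Q_k$ be the intersection of this cone with the affine chart $\mathbb R^n$.

We claim that $S_k\to\mathbb B$. Otherwise, by convexity and after passing to a subsequence, there are $z_k\in S_k$ converging to a point $z$ with $|z|>1$. The point $z/|z|$ is interior to $\operatorname{conv}(\mathbb B\cup\{z\})$, so a fixed neighborhood of it lies in the interior of $S_k$ for large $k$. But $z/|z|$ is an extreme point of $\mathbb B$, and hence a limit of vertices of the $Q_k$. These are not interior to $S_k$, a contradiction.

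Thus for large $k$ the set $S_k$ is bounded, and it is a stacked polytope. Its edge lengths tend to zero uniformly, because the sphere contains no segment. On the other hand, the simplices used in stacking triangulate $S_k$, and all their edges are edges of $S_k$. One of these simplices contains the origin, while its vertices approach the unit sphere. This is impossible. ∎

*Proof of Corollary 3.6.* The body $K=\{\sum x_i^4\le1\}$ is strictly convex, and its boundary lies in no quadric. Let $Q_k\to K$ be projectively unique. If the claim fails, there are polynomials $q_k$ of degree at most two, with coefficient vectors of norm one, that have a zero on every facet of $Q_k$. The diameters of the facets tend to zero by strict convexity. So a limit point of the $q_k$ is a non-zero polynomial vanishing on $\partial K$, a contradiction. ∎

## 9 Concluding remarks

### 9.1 Size of the examples

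We have made no attempt to keep the number of vertices small. How many vertices does a projectively unique polytope need in order to be within $\varepsilon$ of the ball? How large is the smallest 4-polytope that violates Shephard's conjecture?

### 9.2 Simplicial polytopes

Our construction depends on faces that are not simplices. It therefore does not decide whether Theorem 3.5 holds for simplicial 4-polytopes. An approximate form of Theorem 3.2 would be enough, namely a simplicial polytope all of whose realizations are projectively close to a ball.

### 9.3 Inscribed polytopes

In high dimensions there are infinite families of projectively unique polytopes inscribed in a sphere [AZ15]. The points added in Theorem 3.9 need not lie on a prescribed quadric. Is the ball in $\mathbb R^4$ a limit of inscribed projectively unique polytopes?
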